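\documentclass[10pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amssymb,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\del{\partial}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\bP{\mathbf{P}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\bR{\mathbf{R}}
\newcommand\bW{\mathbf{W}}
\newcommand\bX{\mathbf{X}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
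\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\fc{\mathfrak{c}}

\title{\emph{On the Critical Interaction Range in the Derivation of\\ Mean Field Games with Local Coupling Terms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the convergence problem for open-loop Nash equilibria with quadratic control cost and a congestion cost that approximates the local coupling $\kappa m^{p-1}$, where $p\ge2$ is an integer. There are $N$ players on the $d$-dimensional torus, and groups of $p$ players interact within a distance $\eps$. We prove that the equilibrium is approximated by a mean field game (MFG), with an error algebraic in $\eps$ and $1/N$. No relation between $\eps$ and $N$ is assumed, and neither the coupling nor the horizon is small. The limiting coupling constant, however, need not be $\kappa$. When $d(p-1)\ge3$, it equals $\kappa$ exactly when $N^{p-1}\eps^{d(p-1)-2}\to\infty$. At the critical range it is a strictly smaller scattering energy, and below that range it is zero. At the critical range the controls and the individual costs also differ from those of the limiting MFG, by an amount that we compute. The proof combines the Cole--Hopf transformation of the $N$-player problem with the convexity of the MFG potential. It also yields the leading order of the ground state energy of Bose gases with $p$-body interactions in the Gross--Pitaevskii scaling, for all $p$ and $d$.
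\end{abstract}

\noindent\textbf{AMS classification (2020):} 91A16, 49N80, 35Q89, 60K35, 93E20, 81V70.

\section{Introduction}
\label{sec:intro}

Mean field games (MFG), due to Lasry and Lions \cite{LL07} and to Huang, Malham\'e and Caines \cite{HMC06}, replace a game with many small players by two partial differential equations. In models of congestion the cost of a player usually depends on the density at the player's own position. Such a coupling is called local. A finite population has no density, so one has to ask which finite games these models describe.

Our starting point is the work of Nakamura and Saito \cite{NS26}, who extended the analysis of the generalized conditional gradient method in \cite{LP23} to local couplings. Their argument rests on two observations. For a quadratic Hamiltonian, the Cole--Hopf transformation turns the coupling into the potential of a linear equation, so that estimates need no smoothness of the coupling \cite[Proposition 4.11]{NS26}. For a monotone potential game, the optimality gap controls the distance to the equilibrium \cite[Lemma 4.8 and Proposition 5.5]{NS26}. We apply both observations to a question that is not treated there, the limit of many players.

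Let $Q:=(0,T)\times\T^d$ and let $p\ge2$ be an integer. For $c\ge0$, consider the MFG system
\begin{subequations}
\label{eq:mfg}
\begin{alignat}{2}
-\del_tu-\tfrac12\Delta u+\tfrac12|\nabla u|^2&=f_0(x)+c\,m^{p-1}&\quad&\text{in }Q,\label{eq:hjb}\\
\del_tm-\tfrac12\Delta m-\nabla\cdot(m\nabla u)&=0&&\text{in }Q,\label{eq:fp}\\
u(T,\cdot)=g,\qquad m(0,\cdot)&=m_0&&\text{on }\T^d.
\end{alignat}
\end{subequations}
Any other positive viscosity reduces to $1/2$ by rescaling time and costs. In the $N$-player game, player $i$ controls $dX^i_t=\alpha^i_t\,dt+dB^i_t$ and minimizes
\begin{equation}
\label{eq:cost}
J^i(\alpha):=\E\Bigg[\int_0^T\bigg(\frac12|\alpha^i_t|^2+f_0(X^i_t)
+\frac1{N^{p-1}}\sum_{j_2,\dots,j_p}\xi_\eps(X^i_t,X^{j_2}_t,\dots,X^{j_p}_t)\bigg)dt+g(X^i_T)\Bigg].
\end{equation}
The indices $i,j_2,\dots,j_p$ are distinct, and $\xi_\eps\ge0$ is a mollifier of range $\eps$ and mass $\kappa$. For $p=2$ the sum is the usual mollified empirical density of the other players. If the players were independent with density $m$, its mean given $X^i_t$ would be close to $\kappa m^{p-1}(t,X^i_t)$. The expected limit is therefore \eqref{eq:mfg} with $c=\kappa$. The problem is the following.
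\begin{quote}
\emph{For which sequences $\eps_N\to0$ do the Nash equilibria converge to this MFG, and what is their limit for the other sequences?}
\end{quote}

We recall what is known. For continuous nonlocal couplings, convergence was proved for open-loop equilibria in \cite{F17,L16} and for closed-loop equilibria in \cite{CDLL19,L20}. For local couplings, Cardaliaguet \cite{C17} proved the convergence of closed-loop equilibria when $\eps_N$ decays logarithmically. Flandoli, Ghio and Livieri \cite{FGL22} constructed approximate equilibria from the MFG for moderate interactions. Further results on moderate interactions are in \cite{KOS24} and, with common noise and non-exchangeable players, in \cite{D26}. In these regimes $N\eps_N^d\to\infty$, so that each player has many neighbours. The explicitly solvable games of \cite{CCP20} show that singular costs can lead to other phenomena.

A second line of work concerns the ergodic cooperative problem, which is the ground state problem of a Bose gas; see \cite{ADRU22} for this link. There it is known that the mass of the potential must be replaced by a scattering energy. This is due to Dyson \cite{D57} and to Lieb, Seiringer and Yngvason \cite{LY98,LSY00} for $p=2$, and to Nam, Ricaud and Triay \cite{NRT23} for $p=d=3$. Adams, Bru and K\"onig studied the corresponding path measure for $p=2$ as $T\to\infty$ \cite{ABK06a}. They obtained the limit $N\to\infty$ at fixed $T$ for a variant in which the paths interact at all pairs of times \cite{ABK06b}. We know of no result for \eqref{eq:cost} on a finite horizon that reaches the scale where scattering matters.

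Our first objective is to answer the question above for open-loop equilibria and every sequence $\eps_N\to0$. Put $D:=d(p-1)$ and
\begin{equation}
\label{eq:lambda}
\lambda_N:=\frac{\Gamma_\eps}{N^{p-1}},\qquad
\Gamma_\eps:=\begin{cases}\eps^{2-D}&(D\ge3),\\ \log(1/\eps)&(D=2),\\ 1&(D=1).\end{cases}
\end{equation}
If $\lambda_N\to\lambda\in[0,\infty]$, the limit is \eqref{eq:mfg} with $c=\fc(\lambda)$, where $\fc$ is an explicit function that decreases strictly from $\kappa$ to $0$. The reason is that an encounter costs about $\lambda_N$, whereas a quadratic control cost lets the players sidestep it at a cost of order one.

The difficulty is that at the critical range the players are correlated at distance $\eps$, so the equilibrium is not close to a product measure in entropy per player. We deal with this by observing the players only on a time grid. By the Cole--Hopf transformation, the paths between two grid times form a repulsive gas of Brownian bridges. On a short interval this gas is dilute, and its free energy can be computed by the argument of the Lov\'asz local lemma. The result is a smooth convex coupling between the observed positions. The optimality gap then controls the entropy of these positions.

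Our second objective is to find the limits of the controls and of the individual costs. At the critical range they are not those of the MFG that governs the trajectories. Our third objective is to deduce the ground state energy for all $p$ and $d$.

The main results are as follows.
\begin{itemize}
\item Theorem \ref{thm:rate} compares the equilibrium with an MFG for all $N$ and $\eps$, with an explicit rate. It is proved in Section \ref{sec:proof-rate}.
\item Theorem \ref{thm:limit} identifies the limits of the trajectories, controls and costs, and shows that the threshold is sharp. Theorem \ref{thm:ground} gives the ground state energy. Both are proved in Section \ref{sec:proof-limit}.
\end{itemize}
The other sections are arranged as follows.
\begin{itemize}
\item Section \ref{sec:settings} contains the notation, the assumptions and the well-posedness of both games.
\item Section \ref{sec:main} introduces the variational formulations and the effective coupling constant, and states the theorems. The preparatory statements are proved in Section \ref{sec:proof-prelim}.
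\item Section \ref{sec:cr} discusses what remains open.
\end{itemize}
As in \cite{NS26}, statements that are known, or are small variations of known ones, are called Lemmas.

\section{Problem settings}
\label{sec:settings}

\subsection{Notation}

\begin{itemize}
\item Functions on $\T^d=(\R/\Z)^d$ are identified with periodic functions. Paths take values in $\R^d$ and start in $[0,1)^d$. Densities of positions are always taken on the torus.
\item The letters $I,J$ denote subsets of $\{1,\dots,N\}$ with $p$ elements. We write $X^I=(X^i)_{i\in I}$ and $\bX=(X^1,\dots,X^N)$.
\item $\Ent(\cdot|\cdot)$ is the relative entropy. We use its chain rule, Pinsker's inequality, its superadditivity with respect to a product measure, and the Gibbs inequality
\begin{equation}
\label{eq:gibbs}
\E^{\mu}F\le\Ent(\mu|\mu')+\log\E^{\mu'}e^F .
\end{equation}
\item $\bW$ is the law of $N$ independent Brownian motions with initial density $m_0$. A law $\bQ$ of $N$ paths is \emph{admissible} if its initial law is $m_0^{\otimes N}$ and $\Ent(\bQ|\bW)<\infty$. Such a law has a \emph{drift} $\alpha$, for which $\bX_t-\bX_0-\int_0^t\alpha\,ds$ is a $\bQ$-Brownian motion. If $\bQ'$ is admissible with a bounded drift $\alpha'$, then
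\begin{equation}
\label{eq:follmer}
\Ent(\bQ|\bQ')=\frac12\,\E^{\bQ}\int_0^T|\alpha_t-\alpha'_t|^2dt .
\end{equation}
See \cite{F85,Le12} for these facts.
\item For laws of $n$ paths, $\mathbf d(\mu,\mu')$ is the supremum of $\int F\,d(\mu-\mu')$ over all $F$ with $|F|\le1$ that are $1$-Lipschitz for the norm $\max_i\sup_t|X^i_t|$.
\end{itemize}
The letter $C$ denotes positive constants that depend only on $d,p,T,\xi,f_0,g,m_0$. They never depend on $N$ or $\eps$.

\subsection{Assumptions}

Throughout, $d\ge1$, $N\ge p\ge2$ and $0<\eps\le1/4$, and the following conditions hold.
\begin{description}
\item[(D)] $f_0,g,m_0\in C^\infty(\T^d)$, $m_0>0$ and $\int_{\T^d}m_0\,dx=1$.
\item[(K)] $\xi:(\R^d)^p\to[0,\infty)$ is smooth, is invariant under permutations and common translations of its arguments, and vanishes unless $\max_{i,j}|x_i-x_j|\le1$. The function $\zeta(z):=\xi(z_1,\dots,z_{p-1},0)$ on $\R^D$ has mass $\kappa:=\int\zeta\,dz>0$.
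\end{description}
For points of $\T^d$ that have lifts $x$ of diameter at most $\eps$, set $\xi_\eps:=\eps^{-D}\xi(x/\eps)$. Otherwise set $\xi_\eps:=0$. Define
\[
V:=\frac{(p-1)!}{N^{p-1}}\,\xi_\eps,\qquad \cV(\mathbf x):=\sum_if_0(x_i)+\sum_IV(x_I).
\]
The congestion term in \eqref{eq:cost} is then $\sum_{I\ni i}V(X^I_t)$. We also regard $\xi_\eps$ and $V$ as functions of the relative position $z=(x_j-x_p)_{j<p}\in\T^D$. In particular, $\int_{\T^D}V\,dz\le CN^{1-p}$.

\subsection{The well-posedness of MFG}

Classical solvability for a purely quadratic Hamiltonian is known from \cite[Theorem 4.1]{CLLP12}. We need bounds that are uniform in $c$.

\begin{lemma}
\label{lem:mfg}
For each $c\ge0$, the system \eqref{eq:mfg} has a unique classical solution $(u_c,m_c)$, and $m_c>0$. For $c$ in a bounded set, the solutions are bounded in $C^{1+\gamma_0/2,2+\gamma_0}(\overline Q)$ for some $\gamma_0\in(0,1)$. The functions $u_c$, $\nabla u_c$ and $m_c$ depend continuously on $c$ in the uniform norm.
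\end{lemma}

We denote by $P_c$ the law of the solution of $dX_t=-\nabla u_c(t,X_t)\,dt+dB_t$ with initial density $m_0$. Its density at time $t$ is $m_c(t)$.

\subsection{The well-posedness of the $N$-player game}

Let $X^1_0,\dots,X^N_0$ have density $m_0$, and let $B^1,\dots,B^N$ be standard Brownian motions, all independent. An \emph{open-loop control} is a process $\alpha^i$ with $\E\int_0^T|\alpha^i|^2dt<\infty$ that is progressively measurable for the completed filtration $(\mathfrak F_t)$ generated by all these data. A profile $\alpha$ is a \emph{Nash equilibrium} if each $\alpha^i$ minimizes $J^i$ when the other controls are kept fixed.

\begin{lemma}
\label{lem:nash}
Let $\psi>0$ be the solution of the linear problem
\begin{equation}
\label{eq:CH}
\del_t\psi+\tfrac12\Delta\psi=\cV\psi\quad\text{in }(0,T)\times(\T^d)^N,\qquad \psi(T,\mathbf x)=e^{-\sum_ig(x_i)}.
\end{equation}
The game has exactly one Nash equilibrium. It is given by $\alpha^i_t=\nabla_{x_i}\log\psi(t,\bX_t)$.
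\end{lemma}

We write $\bP$ for the law of the equilibrium trajectories, and $\bP^{(n)}$ for the law of the first $n$ of them. Since $\psi$ is symmetric, $\bP$ is exchangeable.

\section{Main Results}
\label{sec:main}

\subsection{Variational formulations}

Both games have a potential. For the MFG, set $\cM_c:=\iint_Qm_c^p\,dxdt$ and
\[
\cJ_c:=\iint_Q\Big(\frac12|\nabla u_c|^2+f_0\Big)m_c\,dxdt+\frac cp\,\cM_c+\int_{\T^d}g\,m_c(T)\,dx .
\]
For the $N$-player game and an admissible law $\bQ$, set
\[
\cK(\bQ):=\frac1N\Ent(\bQ|\bW)+\frac1N\E^{\bQ}\bigg[\int_0^T\cV(\bX_t)\,dt+\sum_ig(X^i_T)\bigg],\qquad
\cJ^N:=-\frac1N\E\log\psi(0,\bX_0).
\]

\begin{lemma}
\label{lem:var}
Let $\bQ$ be admissible with drift $\alpha$.
\begin{itemize}
\item[\textup{(i)}] The function $c\mapsto\cJ_c$ is of class $C^1$, with derivative $\cM_c/p$.
\item[\textup{(ii)}] $\cK(\bQ)=\cJ^N+N^{-1}\Ent(\bQ|\bP)$. In particular, $\cJ^N=\cK(\bP)=\min\cK$.
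\item[\textup{(iii)}] For every $c\ge0$,
\begin{multline}
\label{eq:gap}
\cK(\bQ)-\cJ_c=\frac{p-1}p\,c\,\cM_c\\
+\frac1N\E^{\bQ}\int_0^T\bigg[\sum_i\Big(\frac12|\alpha^i_t+\nabla u_c(t,X^i_t)|^2-c\,m_c^{p-1}(t,X^i_t)\Big)+\sum_IV(X^I_t)\bigg]dt .
\end{multline}
\end{itemize}
\end{lemma}

Identity \eqref{eq:gap} is the $N$-player form of the quadratic lower bound on the optimality gap used in \cite{LP23,NS26}.

\subsection{The effective coupling constant}

The relative position of $p$ independent Brownian motions has the generator
\[
\mathcal L:=\frac12\sum_{j<p}\Delta_{z_j}+\frac12\sum_{j,k<p}\nabla_{z_j}\cdot\nabla_{z_k},
\]
which is $\Delta$ when $p=2$.

\begin{definition}
\label{def:cN}
Let $\omega$ be the solution of $\omega-\mathcal L\omega=V(1-\omega)$ on $\T^D$. The \emph{effective coupling constant} is
\[
c_N:=\int_{\T^D}\xi_\eps\,(1-\omega)\,dz .
\]
\end{definition}

The maximum principle gives $0\le\omega\le1$, and hence $0\le c_N\le\kappa$.

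Let $G$ be the Green function of $1-\mathcal L$ on $\T^D$. If $D\ge3$, let $G_\infty$ be the fundamental solution of $-\mathcal L$ on $\R^D$ that vanishes at infinity. If $D=2$, let $G_\infty\equiv1/(\pi p^{d/2})$, and if $D=1$, let $G_\infty\equiv G(0)$. Let $K$ be the operator on $L^2(\R^D)$ with kernel $(p-1)!\sqrt{\zeta(z)}\,G_\infty(z-z')\sqrt{\zeta(z')}$. We define
\begin{equation}
\label{eq:clambda}
\fc(\lambda):=\big\langle\sqrt\zeta,(1+\lambda K)^{-1}\sqrt\zeta\,\big\rangle\quad(0\le\lambda<\infty),\qquad \fc(\infty):=0 .
\end{equation}

\begin{lemma}
\label{lem:cN}
We have $\fc(0)=\kappa$, $\fc'<0$, and $\fc(\lambda)\to0$ as $\lambda\to\infty$. If $\eps_N\to0$ and $\lambda_N\to\lambda\in[0,\infty]$, then $c_N\to\fc(\lambda)$. Moreover, $c_N\lambda_N\le C$ for all $N$ and $\eps$.
\end{lemma}

\begin{rem}
For $p=2$ and $d=3$ we have $\fc(\lambda)=4\pi\mathfrak a/\lambda$, where $\mathfrak a$ is the scattering length of $-\Delta+\lambda\zeta$. For $p=2$ and $d=2$ we have $\fc(\lambda)=2\pi\kappa/(2\pi+\kappa\lambda)$.
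\end{rem}

\subsection{Explicit rates of convergence}

Set
\begin{equation}
\label{eq:delta}
\eta:=\eps+N^{-1/(2D)},\qquad \delta:=\eta^{1/(D+2)^2}.
\end{equation}

\begin{theorem}
\label{thm:rate}
There is a constant $C$ such that, for all $N\ge p$, $0<\eps\le1/4$ and $1\le n\le N$,
\[
|\cJ^N-\cJ_{c_N}|\le C\delta,\qquad \mathbf d\big(\bP^{(n)},P_{c_N}^{\otimes n}\big)\le Cn\sqrt\delta .
\]
\end{theorem}

\begin{theorem}
\label{thm:limit}
Let $N\to\infty$ and $\eps_N\to0$, and let $\alpha$ be the Nash equilibrium.
\begin{itemize}
\item[\textup{(i)}] Suppose that $\lambda_N\to\lambda\in[0,\infty]$. Put $c:=\fc(\lambda)$ and $\mathcal D:=-\lambda\fc'(\lambda)\cM_c/p$, with $\mathcal D:=0$ if $\lambda=\infty$. Then $\bP^{(n)}\to P_c^{\otimes n}$ weakly for each $n$, and
\begin{align}
\frac12\,\E\int_0^T|\alpha^1_t+\nabla u_c(t,X^1_t)|^2dt&\longrightarrow\mathcal D,\label{eq:control}\\
J^1(\alpha)&\longrightarrow\int_{\T^d}u_c(0)\,m_0\,dx-(p-1)\mathcal D.\label{eq:value}
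\end{align}
The constant $\mathcal D$ is positive if and only if $0<\lambda<\infty$.
\item[\textup{(ii)}] Suppose that $m_0$ is not constant. Then $\bP^{(1)}\to P_\kappa$ weakly if and only if $\lambda_N\to0$.
\end{itemize}
\end{theorem}

\begin{theorem}
\label{thm:ground}
Let $E_N$ be the lowest eigenvalue of $H_N:=-\frac12\sum_i\Delta_{x_i}+\sum_IV(x_I)$ on $(\T^d)^N$. If $N\to\infty$, $\eps_N\to0$ and $\lambda_N\to\lambda\in[0,\infty]$, then $E_N/N\to\fc(\lambda)/p$.
\end{theorem}

\begin{rem}
These results relate to earlier work as follows.
\begin{enumerate}
\item Let $p=2$, $d\ge3$ and $\eps_N=N^{-\beta}$. Moderate interactions require $\beta<1/d$. By Theorem \ref{thm:limit}, the expected MFG is correct for all $0<\beta<1/(d-2)$, which includes games where a typical player has no neighbour. It is wrong for all $\beta\ge1/(d-2)$. The result of \cite{C17} concerns closed-loop equilibria and is not contained in ours.
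\item The kernel $\xi$ need not be positive definite. Only the limiting coupling is monotone.
\item Theorem \ref{thm:ground} recovers, on the torus, the leading energies found in \cite{LY98,LSY00,NRT23}. We have not seen it in the literature for $p\ge4$. Its proof uses neither Dyson's lemma nor Temple's inequality.
\end{enumerate}
\end{rem}

\section{Proofs of Lemmas \ref{lem:mfg}, \ref{lem:nash}, \ref{lem:var} and \ref{lem:cN}}
\label{sec:proof-prelim}

\begin{proof}[Proof of Lemma \ref{lem:mfg}]
Replace $c\,m^{p-1}$ by $h(m):=c\min\{m^{p-1},\beta\}$ with $\beta\ge1$. For this bounded, Lipschitz and nondecreasing coupling, a classical solution exists by \cite[Theorem 2.8]{NS26}. The maximum principle gives $m>0$ and $u\ge\min g-T\|f_0\|_\infty$.

We bound $m$ independently of $\beta$, using the order structure of the Cole--Hopf variables noticed in \cite{G12}. The function $w:=u+\log m$ solves
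\[
\del_tw-\tfrac12\Delta w-\tfrac12|\nabla w|^2=-f_0-h(m).
\]
Put $k:=1+\|f_0\|_\infty$ and
\[
r(t):=1+\log\|m_0\|_\infty+2kt,\qquad \bar u(t):=\max g+\int_t^T\big(h(e^{r(s)})+k\big)ds .
\]
Suppose that $\max\{u-\bar u,\ w-\bar u-r\}$ has a positive maximum on $\overline Q$, at a point $(t,x)$.
\begin{itemize}
\item If the first entry attains it, then $t<T$ and $m\le e^r$ there. Equation \eqref{eq:hjb} gives $h(e^r)+k\le f_0+h(m)$, which is impossible.
\item If the second entry attains it, then $m\ge e^r$ there, and so $t>0$. The equation for $w$ gives $k-h(e^r)\le-f_0-h(m)$, which is also impossible.
\end{itemize}
Thus $u\le\bar u$ and $w\le\bar u+r$. Hence $|u|$ and $m=e^{w-u}$ are bounded uniformly in $\beta$, and locally uniformly in $c$. For large $\beta$ the truncation is inactive.

The functions $e^{-u}$ and $e^{w}$ solve a backward and a forward heat equation with the bounded potential $f_0+c\,m^{p-1}$. Linear $L^q$ estimates, applied first to $e^{-u}$ and then to $e^w$, give a uniform H\"older bound on $m$. Schauder estimates give the stated bounds. Uniqueness follows from monotonicity \cite{LL07}, and continuity in $c$ follows from compactness and uniqueness.
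\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nash}]
The smooth function $\Phi:=-\log\psi$ solves $-\del_t\Phi-\frac12\Delta\Phi+\frac12|\nabla\Phi|^2=\cV$. By It\^o's formula, every profile satisfies
\[
\E\bigg[\int_0^T\Big(\frac12|\alpha_t|^2+\cV(\bX_t)\Big)dt+\sum_ig(X^i_T)\bigg]
=\E\Phi(0,\bX_0)+\frac12\E\int_0^T|\alpha_t+\nabla\Phi(t,\bX_t)|^2dt .
\]
The left-hand side differs from $J^i$ by a term that does not depend on $\alpha^i$. Its minimizer $\alpha_t=-\nabla\Phi(t,\bX_t)$ is therefore an equilibrium.

For uniqueness we use the decoupling argument of \cite{MPY94}. At any equilibrium, differentiating $J^i$ in $\alpha^i$ gives
\[
\alpha^i_t=-\E\bigg[\nabla g(X^i_T)+\int_t^T\nabla_{x_i}\cV(\bX_s)\,ds\ \bigg|\ \mathfrak F_t\bigg].
\]
By the differentiated equation, the process $\nabla\Phi(t,\bX_t)$ has drift $\nabla^2\Phi\,(\alpha+\nabla\Phi)-\nabla\cV$. So $Y_t:=\alpha_t+\nabla\Phi(t,\bX_t)$ satisfies $Y_t=-\E[\int_t^T\nabla^2\Phi\,Y_s\,ds\,|\,\mathfrak F_t]$. Gronwall's inequality for $\E|Y_t|$ yields $Y=0$.
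\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:var}]
Testing \eqref{eq:hjb} for $u_c$ with $m_{c'}$ gives
\[
\cJ_{c'}+\frac{c-c'}p\cM_{c'}=\int_{\T^d}u_c(0)m_0\,dx
+\iint_Q\Big(\frac12|\nabla u_c-\nabla u_{c'}|^2m_{c'}+\frac cp\,m_{c'}^p-c\,m_c^{p-1}m_{c'}\Big)dxdt .
\]
For $c'=c$ this reads
\begin{equation}
\label{eq:Jc}
\cJ_c=\int_{\T^d}u_c(0)m_0\,dx-\frac{p-1}p\,c\,\cM_c .
\end{equation}
For general $c'$, Young's inequality shows that the right-hand side is at least $\cJ_c$. Exchanging $c$ and $c'$, we find
\[
(c'-c)\cM_{c'}\le p\,(\cJ_{c'}-\cJ_c)\le(c'-c)\cM_c .
\]
Since $\cM_c$ is continuous in $c$, this proves (i).

By \eqref{eq:CH} and Girsanov's theorem,
\[
\frac{d\bP}{d\bW}=\frac1{\psi(0,\bX_0)}\exp\bigg(-\int_0^T\cV(\bX_t)\,dt-\sum_ig(X^i_T)\bigg),
\]
which gives (ii). For (iii), apply It\^o's formula to $u_c(t,X^i_t)$ under $\bQ$, and use \eqref{eq:follmer} and \eqref{eq:Jc}.
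\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cN}]
Let $h_t$ be the heat kernel of $\mathcal L$ on $\R^D$. It is a Gaussian density with covariance $t\Sigma$, where $\det\Sigma=p^d$. We have
\[
G(z)=\sum_{n\in\Z^D}\int_0^\infty e^{-t}h_t(z+n)\,dt,
\]
and the terms with $n\ne0$ have a bounded sum near $z=0$. Rescaling the term $n=0$ shows that $\Gamma_\eps^{-1}G(\eps\,\cdot)\to G_\infty$ in $L^1_{\rm loc}(\R^D)$ as $\eps\to0$. Restricting that term to $\eps^2\le t\le1$ shows that $G\ge\Gamma_\eps/C$ on the support of $V$. Since $\omega=G*[V(1-\omega)]$, we obtain $1\ge\omega(0)\ge c_N\lambda_N/C$.

Define $K_\eps$ as $K$, with $\Gamma_\eps^{-1}G(\eps\,\cdot)$ in place of $G_\infty$. This operator is self-adjoint and nonnegative, and $K_\eps\to K$ in norm by Young's convolution inequality. The function $\varphi(z):=\sqrt{\zeta(z)}\,(1-\omega(\eps z))$ solves $\varphi+\lambda_NK_\eps\varphi=\sqrt\zeta$. Hence
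\begin{equation}
\label{eq:BS}
c_N=\big\langle\sqrt\zeta,(1+\lambda_NK_\eps)^{-1}\sqrt\zeta\,\big\rangle,
\end{equation}
which proves the convergence when $\lambda<\infty$.

If $Kv=0$, then $\sqrt\zeta\,v=0$ when $D\ge3$, and $\int\sqrt\zeta\,v=0$ when $D\le2$. In both cases $\sqrt\zeta$ is orthogonal to $\ker K$. By the spectral theorem, $\fc(\lambda)=\int(1+\lambda k)^{-1}\varpi(dk)$ for a measure $\varpi$ of mass $\kappa$ on $(0,\|K\|]$. This gives the properties of $\fc$. Finally, the right-hand side of \eqref{eq:BS} is nonincreasing in $\lambda_N$. If $\lambda_N\to\infty$, then $\limsup c_N\le\fc(\lambda')$ for every finite $\lambda'$, and so $c_N\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:rate}}
\label{sec:proof-rate}

In this section we write $c=c_N$, $(u,m)=(u_c,m_c)$ and $\gamma:=c\,m^{p-1}$. Since $c\le\kappa$, the bounds of Lemma \ref{lem:mfg} are uniform. In particular, $m$ and $\gamma$ are Lipschitz on $\overline Q$, and $\nabla u$ is Lipschitz in $x$ and $\frac12$-H\"older in $t$.

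We have $-C\le\cJ^N\le\cK(\bW)\le C$. By \eqref{eq:follmer} and exchangeability, the equilibrium therefore satisfies
\begin{equation}
\label{eq:energy}
\E\int_0^T|\alpha^i_t|^2dt\le C .
\end{equation}
We may assume that $\delta$ is smaller than a constant depending on the data, since otherwise the theorem is trivial. Choose $\sigma\in[\delta,2\delta]$ such that $T/\sigma^{2D+1}$ is an integer, and set
\[
\tau:=\sigma^{2D+1},\qquad \theta:=\sigma\tau,\qquad \ell:=\sqrt{\tau/\sigma}=\sigma^D .
\]
These are a time step, a time margin and a length. Since $\eta\le\sigma^{(D+2)^2}$, they satisfy
\begin{equation}
\label{eq:scales}
\begin{gathered}
\sqrt\tau\le\ell\le\sigma,\qquad \theta^{-(D+2)/2}\eta\le\sigma,\qquad \ell^{-d}\le\theta^{-D/2}\le\sigma N,\\
N^{-1/d}\le\theta,\qquad \sigma^{-D-1}\eta\le\tau .
\end{gathered}
\end{equation}
Put $t_k:=k\tau$ and $\Theta_k:=[t_k+\theta,t_{k+1}-\theta]$. Sums over $k$ run from $0$ to $T/\tau-1$. We call $S:=(\bX_{t_k})_{0\le k\le T/\tau}$ the \emph{skeleton}.

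Let $R$ be the law of the Euler scheme
\[
dX_t=-\nabla u(t_k,X_{t_k})\,dt+dB_t\qquad(t_k\le t<t_{k+1})
\]
with initial density $m_0$. Let $r_t$ be its density at time $t$, and put $\bR:=R^{\otimes N}$. For $s\le\tau$, the map $x\mapsto x-s\nabla u(t_k,x)$ is a diffeomorphism of $\T^d$ with Jacobian at least $1-C\tau$. Hence $r_t$ is bounded. We fix a constant $C_1$, depending only on the data, such that $r_t\le C_1$ and $\gamma\le C_1$. By \eqref{eq:follmer} and Pinsker's inequality,
\begin{equation}
\label{eq:euler}
\Ent(R|P_c)\le C\tau,\qquad \|r_t-m(t)\|_{L^1}\le C\sqrt\tau .
\end{equation}
A constant drift does not change a Brownian bridge. So, under $\bR$ and given $S$, the pieces $X^i|_{[t_k,t_{k+1}]}$ are independent Brownian bridges in $\R^d$. We denote this conditional expectation by $\E_S$.

For a law $\bQ$ with $\Ent(\bQ|\bR)<\infty$, let $\cE(\bQ):=N^{-1}\Ent(\bQ|\bR)$. Let $\cE_S(\bQ)$ be the same quantity for the laws of the skeleton. Define
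\begin{gather*}
\cF(\bQ):=\cE(\bQ)+\frac1N\E^{\bQ}\int_0^T\sum_IV(X^I_t)\,dt-\E^{\bQ}\Lambda+\frac{p-1}p\,c\,\cM_c,\\
\Lambda:=\frac\tau N\sum_{k}\sum_i\gamma(t_k,X^i_{t_k}).
\end{gather*}

\begin{prop}
\label{prop:reduce}
Every admissible $\bQ$ satisfies $|\cK(\bQ)-\cJ_c-\cF(\bQ)|\le C\sqrt\tau\,(1+\cE(\bQ))$.
\end{prop}

\begin{proof}
By \eqref{eq:follmer}, $\cF(\bQ)$ is the right-hand side of \eqref{eq:gap} with $\nabla u$ and $\gamma$ evaluated at $(t_k,X^i_{t_k})$ for $t_k\le t<t_{k+1}$. This changes their values by at most $Ce^i_t$, where $e^i_t:=\sqrt\tau+|X^i_t-X^i_{t_k}|$. The drift of $\bQ$ satisfies $N^{-1}\E^{\bQ}\int_0^T|\alpha|^2dt\le C(1+\cE(\bQ))$, so
\[
\frac1N\sum_i\E^{\bQ}\int_0^T(e^i_t)^2dt\le C\tau\,(1+\cE(\bQ)).
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We next set aside the players who move too fast or start in a crowded place. Fix
\[
L:=1+2TC_1,\qquad M:=2^dC_1e^{4L}+p .
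\]
Divide $\T^d$ into congruent cubes with side between $\ell$ and $2\ell$. A cube is \emph{crowded} at step $k$ if it contains more than $MN\ell^d$ of the points $X^j_{t_k}$. Let $\cG_k$ be the set of players $i$ such that $|X^i_{t_{k+1}}-X^i_{t_k}|\le\ell$ and the cube of $X^i_{t_k}$ is not crowded. This set depends only on $S$. Put $n_k:=N-|\cG_k|$.

For $t\in\Theta_k$, let $b_i(t,\cdot)$ be the density of $X^i_t$ under $\bR$ given $S$, and set
\[
\rho(t,x):=\frac1N\sum_{i\in\cG_k}b_i(t,x).
\]
Each $b_i$ is a periodized Gaussian with variance between $\theta/2$ and $\tau/4$. In particular, $b_i\le C\theta^{-d/2}$.

\begin{prop}
\label{prop:good}
For every $k$ the following hold.
\begin{itemize}
\item[\textup{(i)}] $\rho\le C\sigma^{-d}$ on $\Theta_k\times\T^d$.
\item[\textup{(ii)}] $L\,\E^{\bQ}n_k\le N\cE_S(\bQ)+C\sigma N$ whenever $\cE(\bQ)<\infty$.
\item[\textup{(iii)}] $\E^{\bR}\big[V(X^I_t)\,1_{\{i\notin\cG_k\}}\big]\le C\sigma N^{1-p}$ for $i\in I$ and $t\in[0,T]$.
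\end{itemize}
\end{prop}

\begin{proof}
(i) For $i\in\cG_k$, the centre of $b_i$ is within $\ell$ of $X^i_{t_k}$, and its variance is at most $\ell^2$. Hence
\[
b_i(t,x)\le C\theta^{-d/2}\sum_{n\in\Z^d}e^{-|x+n-X^i_{t_k}|/\ell}.
\]
Summing cube by cube gives $\rho\le C\theta^{-d/2}\ell^d=C\sigma^{-d}$.

(ii) We have $n_k\le n'+n''$, where $n'$ counts the increments longer than $\ell$ and $n''$ counts the players in crowded cubes. Under $\bR$, an increment is longer than $\ell$ with probability at most $C\tau/\ell^2=C\sigma$. Thus $\E^{\bR}e^{2Ln'}\le e^{C\sigma N}$.

For a family $\mathcal C$ of cubes, let $N_{\mathcal C}$ be the number of players in them at time $t_k$. By the choice of $M$,
\[
\E^{\bR}e^{4LN_{\mathcal C}}\le\exp\big(e^{4L}NC_1(2\ell)^d|\mathcal C|\big)\le\exp\big(2LMN\ell^d|\mathcal C|\big).
\]
If $\mathcal C$ is the family of crowded cubes, then $2Ln''\le4LN_{\mathcal C}-2LMN\ell^d|\mathcal C|$. There are at most $2^{\ell^{-d}}$ families. Summing over all of them gives $\E^{\bR}e^{2Ln''}\le2^{\ell^{-d}}\le e^{\sigma N}$. The Cauchy--Schwarz inequality yields $\E^{\bR}e^{Ln_k}\le e^{C\sigma N}$. Now apply \eqref{eq:gibbs} to the laws of the skeleton.

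(iii) If $i\notin\cG_k$, then either the increment of $X^i$ is longer than $\ell$, or the cube of $X^i_{t_k}$ contains more than $MN\ell^d-p$ players from outside $I$. Call this event $\mathcal B$. Given $X^i$, the number of these players is binomial with mean at most $\bar n:=2^dC_1N\ell^d$. Since $N\ell^d\ge1/\sigma$, we have $MN\ell^d-p\ge2\bar n$, and Chebyshev's inequality gives $\bR(\mathcal B)\le C\sigma+1/\bar n\le C\sigma$.

The pair $(X^i,1_{\mathcal B})$ is independent of the other players of $I$, whose densities are at most $C_1$. Integrating $V$ in their positions gives the factor $CN^{1-p}$.
\end{proof}

The next lemma is a weighted form of the Lov\'asz local lemma \cite{EL75}, together with a converse of Janson--Suen type. The proof follows the arguments of \cite{EL75,BS89}; see \cite{SS05} for the relation with repulsive gases. We write $I\sim J$ if $I\ne J$ and $I\cap J\ne\emptyset$.

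\begin{lemma}
\label{lem:LLL}
Let $Y_1,\dots,Y_N$ be independent random elements. For $I$ in a family $\mathcal I$, let $\chi_I\in[0,1)$ be a function of $(Y_i)_{i\in I}$. Assume that $\sum_{I\ni i}\E\chi_I\le q\le1/(8p)$ for every $i$. For $\cS\subset\mathcal I$, set
\[
Z_{\cS}:=\E\prod_{I\in\cS}(1-\chi_I),\qquad \langle F\rangle_{\cS}:=Z_{\cS}^{-1}\,\E\Big[F\prod_{I\in\cS}(1-\chi_I)\Big].
\]
If $F\ge0$ depends on at most $2p$ of the $Y_i$, then
\begin{equation}
\label{eq:LLL1}
\langle F\rangle_{\cS}\le(1-4pq)^{-1}\E F\le2\,\E F .
\end{equation}
Moreover,
\begin{equation}
\label{eq:LLL2}
\sum_{I}\E\chi_I-2\sum_I\sum_{J\sim I}\E[\chi_I\chi_J]\le-\log Z_{\mathcal I}\le(1+Cq)\sum_I\E\chi_I .
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{eq:LLL1} by induction on $|\cS|$. Let $\cS'$ consist of the members of $\cS$ that contain no variable of $F$. If $\cS'=\cS$, then $\langle F\rangle_{\cS}=\E F$. Otherwise, independence gives $\langle F\rangle_{\cS}\le\E F\cdot Z_{\cS'}/Z_{\cS}$. By the induction hypothesis,
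\[
\frac{Z_{\cS}}{Z_{\cS'}}\ge1-\sum_{I\in\cS\setminus\cS'}\langle\chi_I\rangle_{\cS'}\ge1-4pq .
\]

For \eqref{eq:LLL2}, order the family $\mathcal I$. Then $-\log Z_{\mathcal I}=-\sum_I\log(1-x_I)$, where $x_I:=\langle\chi_I\rangle_{\cS}$ and $\cS$ is the set of predecessors of $I$. By \eqref{eq:LLL1}, $x_I\le(1-4pq)^{-1}\E\chi_I\le2q$, which gives the upper bound. Let $\cS'$ consist of the members of $\cS$ disjoint from $I$. Since $Z_{\cS}\le Z_{\cS'}$,
\[
x_I\ge\Big\langle\chi_I\Big(1-\sum_{J\in\cS\setminus\cS'}\chi_J\Big)\Big\rangle_{\cS'}\ge\E\chi_I-2\sum_{J\sim I}\E[\chi_I\chi_J].
\]
The lower bound follows from $-\log(1-x_I)\ge x_I$.
\end{proof}

We shall apply the lemma to the bridges of step $k$ and the family of all $I\subset\cG_k$. Set
\[
A_I:=\int_{\Theta_k}V(X^I_t)\,dt,\qquad \chi_I:=1-e^{-A_I},\qquad
\mathcal A_k:=\sum_{I\subset\cG_k}A_I,\qquad Z_k:=\E_S\,e^{-\mathcal A_k}.
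\]
The effective constant appears when one computes $\E_S\chi_I$. The relation between such expectations and scattering lengths goes back to Kac \cite{K74}.

\begin{prop}
\label{prop:group}
Let $a:=(p-1)!\,N^{1-p}c$. For every skeleton and every $I\subset\cG_k$,
\[
\bigg|\E_S\chi_I-a\int_{\Theta_k}\int_{\T^d}\prod_{i\in I}b_i\,dxdt\bigg|\le C\tau\sigma N^{1-p}.
\]
\end{prop}

\begin{proof}
Shift time so that $t_k=0$, and let $Y_t$ be the relative position of the players of $I$. For $t\in\Theta_k$, its density $\nu_t$ on $\T^D$ is a periodized Gaussian with covariance at least $\theta/C$. Hence
\[
\nu_t\le C\theta^{-D/2},\qquad |\nabla\nu_t|\le C\theta^{-(D+1)/2},\qquad \nu_t(0)=\int_{\T^d}\prod_{i\in I}b_i(t,x)\,dx .
\]
The drift $(X^i_\tau-X^i_t)/(\tau-t)$ of the $i$th bridge is Gaussian. Its mean has length at most $\ell/\tau=\theta^{-1/2}$, and its variance is $t/(\tau(\tau-t))\le1/\theta$. So the drift $\beta_t$ of $Y_t$ satisfies $(\E_S|\beta_t|^r)^{1/r}\le C(r)\theta^{-1/2}$ for every finite $r$.

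Put $U:=V(1-\omega)\ge0$. Then $\mathcal L\omega=\omega-U$ and $\int U\,dz=a\le CN^{1-p}$. Let $\chi_t:=1-\exp(-\int_\theta^tV(Y_s)\,ds)$, so that $d\chi_t=(1-\chi_t)V(Y_t)\,dt$. The drift of $\chi_t(1-\omega(Y_t))$ is
\[
(1-\chi_t)U-\chi_t(\mathcal L\omega+\beta_t\cdot\nabla\omega)=U-\chi_t(\omega+\beta_t\cdot\nabla\omega).
\]
Therefore
\begin{equation}
\label{eq:ito}
\E_S\chi_I=\int_{\Theta_k}\E_SU(Y_t)\,dt+\E_S[\chi_I\,\omega(Y_{\tau-\theta})]
-\int_{\Theta_k}\E_S\big[\chi_t(\omega+\beta_t\cdot\nabla\omega)(Y_t)\big]dt .
\end{equation}
Since $U$ is supported in $\{|z|\le C\eps\}$,
\[
|\E_SU(Y_t)-a\nu_t(0)|\le CN^{1-p}\theta^{-(D+1)/2}\eps .
\]

It remains to bound the last two terms of \eqref{eq:ito}. Fix $s$ with $1-\frac1D<\frac1s<1-\frac1{D+1}$. Then $G\in W^{1,s}(\T^D)$, and $\omega=G*U$ gives $\|\omega\|_{W^{1,s}}\le CN^{1-p}$. Also,
\[
\E_S\chi_t^{D+1}\le\E_SA_I\le C\theta^{-D/2}N^{1-p}.
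\]
Apply H\"older's inequality with exponents $D+1$, $s$ and $r$, where $\frac1{D+1}+\frac1s+\frac1r=1$. Since $N^{(1-p)/(D+1)}\le\eta$, we obtain
\[
\E_S[\chi_t\,\omega(Y_t)]\le CN^{1-p}\theta^{-D/2}\eta,\qquad
\E_S\big[\chi_t|\beta_t||\nabla\omega(Y_t)|\big]\le CN^{1-p}\theta^{-(D+1)/2}\eta .
\]
As $\theta\le\tau$, the total error is at most $C\tau N^{1-p}\theta^{-(D+2)/2}\eta$. We conclude by \eqref{eq:scales}.
\end{proof}

The following estimate replaces the singular interaction by a convex local energy.

\begin{prop}
\label{prop:free}
For every skeleton, Lemma \ref{lem:LLL} applies with $q=C\sigma^{-D}\tau$, and
\[
\bigg|\frac1N\log Z_k+\frac cp\int_{\Theta_k}\int_{\T^d}\rho^p\,dxdt\bigg|\le C\tau\sigma .
\]
\end{prop}

\begin{proof}
All sets of players in this proof are subsets of $\cG_k$. There are four steps.

\smallskip\noindent\emph{Step 1. The gas is dilute.}
Let $I'$ have $r$ elements, where $1\le r\le p-1$, and put
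\[
B_{I'}:=(N\eps^d)^{1-r}\int_{\Theta_k}1\big\{\operatorname{diam}X^{I'}_t\le\eps\big\}\,dt ,
\]
with the diameter taken on the torus. We have $V\le CN^{1-p}\eps^{-D}$, and $V$ vanishes unless its arguments are within $\eps$ of each other. By Proposition \ref{prop:good} (i),
\begin{equation}
\label{eq:degree}
\sum_{J\supset I'}\E_S\big[A_J\,\big|\,X^{I'}\big]\le\int_{\Theta_k}(CN\sigma^{-d})^{p-r}\int_{(\T^d)^{p-r}}V(X^{I'}_t,y)\,dy\,dt\le C\sigma^{-D}B_{I'} .
\end{equation}
If $r=1$, then $B_{I'}\le\tau$. Hence
\begin{equation}
\label{eq:q}
\sum_{I\ni i}\E_S\chi_I\le\sum_{I\ni i}\E_SA_I\le q:=C\sigma^{-D}\tau .
\end{equation}
Note that $q=C\sigma^{D+1}$. So $q\le1/(8p)$ for small $\sigma$, and $q^2\le C\tau\sigma$.

\smallskip\noindent\emph{Step 2. The main term.}
Expand $\int\rho^p\,dx$ as a sum over $p$-tuples of players. At most $CN^{p-1}$ tuples have a repeated index, and each contributes at most $CN^{-p}\theta^{-D/2}$. Their total is at most $C\sigma$ by \eqref{eq:scales}. Since $aN^{p-1}/p!=c/p$, summing Proposition \ref{prop:group} over $I$ gives
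\begin{equation}
\label{eq:main-term}
\bigg|\frac1N\sum_I\E_S\chi_I-\frac cp\int_{\Theta_k}\int_{\T^d}\rho^p\,dxdt\bigg|\le C\tau\sigma .
\end{equation}
By \eqref{eq:LLL2} and \eqref{eq:q}, $-\log Z_k\le\sum_I\E_S\chi_I+Cq^2N$. This proves the upper bound on $-\log Z_k$.

\smallskip\noindent\emph{Step 3. The lower bound when $\lambda_N>\sigma^{-D-1}$.}
Lemma \ref{lem:cN} gives $c\le C\sigma^{D+1}$, and Proposition \ref{prop:good} (i) gives $\int\rho^p\,dx\le C\sigma^{-D}$. The main term is thus at most $C\tau\sigma$, and $-\log Z_k\ge0$ suffices.

\smallskip\noindent\emph{Step 4. The lower bound when $\lambda_N\le\sigma^{-D-1}$.}
We claim that, for $t\in\Theta_k$ and every nonempty $I'\subsetneq I$,
\begin{equation}
\label{eq:overlap}
\E_S\big[B_{I'}\,\big|\,X^I_t\big]\le C\tau .
\end{equation}
This is clear for $r=|I'|=1$, which is the only case when $p=2$. Let $r\ge2$ and $t'\in\Theta_k$. Given $X^I_t$, the positions $X^j_{t'}$, $j\in I'$, are independent Gaussians with variance at least $\frac12\min\{|t-t'|,\theta\}$. Setting $y(h):=N^{-1}\max\{\eps^2,h\}^{-d/2}$, we deduce
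\[
\E_S\big[B_{I'}\,\big|\,X^I_t\big]\le C\int_0^\tau y(\min\{h,\theta\})^{r-1}dh .
\]
Put $h_0:=N^{-1/d}\le\theta$. For $h\ge h_0$ the integrand is at most $N^{-1/2}$. By \eqref{eq:lambda}, $\int_0^1y^{p-1}dh\le C\lambda_N$. So H\"older's inequality gives
\[
\int_0^{h_0}y^{r-1}dh\le h_0^{\frac{p-r}{p-1}}(C\lambda_N)^{\frac{r-1}{p-1}}\le CN^{-1/D}\sigma^{-D-1}.
\]
Both contributions are at most $C\sigma^{-D-1}\eta\le C\tau$, which proves \eqref{eq:overlap}.

If $J\cap I=I'$, then $\E_S[A_J|X^I]=\E_S[A_J|X^{I'}]$. Thus \eqref{eq:degree} and \eqref{eq:overlap} yield
\[
\sum_{J\sim I}\E_S[\chi_I\chi_J]\le C\sigma^{-D}\sum_{\emptyset\ne I'\subsetneq I}\int_{\Theta_k}\E_S\big[V(X^I_t)B_{I'}\big]dt\le Cq\,\E_SA_I .
\]
By \eqref{eq:q}, the sum over $I$ is at most $Cq^2N$. The lower bound follows from \eqref{eq:LLL2} and \eqref{eq:main-term}.
\end{proof}

We can now bound $\cF$ from both sides. The first bound holds for any initial law.

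\begin{prop}
\label{prop:lower}
If $\cE(\bQ)<\infty$, then $\cF(\bQ)\ge\frac12\cE_S(\bQ)-C\sigma$.
\end{prop}

\begin{proof}
Since $V\ge0$, the total interaction is at least $\sum_k\mathcal A_k$. Under $\bR$, the $\mathcal A_k$ are independent given $S$. The chain rule and \eqref{eq:gibbs}, applied conditionally on $S$, give
\[
\cE(\bQ)+\frac1N\E^{\bQ}\int_0^T\sum_IV(X^I_t)\,dt\ge\cE_S(\bQ)-\frac1N\sum_k\E^{\bQ}\log Z_k .
\]
For $i\in\cG_k$ and $t\in\Theta_k$ we have $|\gamma(t_k,X^i_{t_k})-\int\gamma(t)b_i(t)\,dx|\le C\ell$. Since $|\Theta_k|=(1-2\sigma)\tau$,
\[
\Lambda\le\sum_k\int_{\Theta_k}\int_{\T^d}\gamma\rho\,dxdt+\frac{C_1\tau}N\sum_kn_k+C\sigma .
\]
Propositions \ref{prop:free} and \ref{prop:good} (ii) now imply
\[
\cF(\bQ)\ge\Big(1-\frac{C_1T}L\Big)\cE_S(\bQ)
+c\,\E^{\bQ}\sum_k\int_{\Theta_k}\int_{\T^d}\Big(\frac{\rho^p}p-m^{p-1}\rho+\frac{p-1}p\,m^p\Big)dxdt-C\sigma .
\]
The integrand is nonnegative by convexity, and $C_1T/L\le1/2$.
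\end{proof}

\begin{prop}
\label{prop:upper}
There is an admissible law $\bQ^*$ with $\cF(\bQ^*)\le C\sigma$ and $\cE(\bQ^*)\le C$.
\end{prop}

\begin{proof}
Define $d\bQ^*:=\prod_kZ_k^{-1}e^{-\mathcal A_k}\,d\bR$. The density is bounded and has conditional mean one given $S$. So the skeleton has the same law under $\bQ^*$ and $\bR$, and $\bQ^*$ is admissible. By Proposition \ref{prop:free},
\[
\cE(\bQ^*)+\frac1N\sum_k\E^{\bQ^*}\mathcal A_k=-\frac1N\sum_k\E^{\bR}\log Z_k
\le\frac cp\sum_k\int_{\Theta_k}\E^{\bR}\int_{\T^d}\rho^p\,dxdt+C\sigma .
\]
We have $\rho\le N^{-1}\sum_{i=1}^Nb_i$, and under $\bR$ the $b_i(t)$ are independent with mean $r_t$. The tuples with a repeated index contribute at most $C\sigma$, as before. Using \eqref{eq:euler}, we get
\[
\E^{\bR}\int_{\T^d}\rho^p\,dx\le\int_{\T^d}r_t^p\,dx+C\sigma\le\int_{\T^d}m(t)^p\,dx+C\sigma .
\]
Therefore
\begin{equation}
\label{eq:up1}
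\cE(\bQ^*)+\frac1N\sum_k\E^{\bQ^*}\mathcal A_k\le\frac cp\,\cM_c+C\sigma .
\end{equation}

The part of the interaction that is not contained in $\sum_k\mathcal A_k$ is at most
\[
\sum_k\int_{t_k}^{t_{k+1}}\sum_IV(X^I_t)\Big(1_{\{t\notin\Theta_k\}}+\sum_{i\in I}1_{\{i\notin\cG_k\}}\Big)dt .
\]
The indicators depend only on $S$. Under $\bQ^*$ and given $S$, the bridges of step $k$ have the law $\langle\cdot\rangle_{\mathcal I}$ of Lemma \ref{lem:LLL}. Hence \eqref{eq:LLL1} gives $\E^{\bQ^*}[V(X^I_t)\,|\,S]\le2\,\E_SV(X^I_t)$ for every $I$. We have $\E^{\bR}V(X^I_t)\le CN^{1-p}$. Together with Proposition \ref{prop:good} (iii), this shows that the remaining interaction has $\bQ^*$-expectation at most $C\sigma N$.

Finally, \eqref{eq:euler} gives
\[
\E^{\bQ^*}\Lambda=\tau\sum_k\int_{\T^d}\gamma(t_k)\,r_{t_k}\,dx\ge c\,\cM_c-C\sigma .
\]
Combining these bounds with \eqref{eq:up1}, we obtain $\cF(\bQ^*)\le C\sigma$. The entropy bound is contained in \eqref{eq:up1}.
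\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
By \eqref{eq:follmer} and \eqref{eq:energy}, $\cE(\bP)\le C$. Lemma \ref{lem:var} (ii) and Propositions \ref{prop:reduce}, \ref{prop:lower} and \ref{prop:upper} give
\[
\tfrac12\cE_S(\bP)-C\sigma\le\cJ^N-\cJ_c\le\cK(\bQ^*)-\cJ_c\le C\sigma .
\]
This proves the first estimate. It also shows that $\cE_S(\bP)\le C\sigma$.

Form $\lfloor N/n\rfloor$ disjoint groups of $n$ players. By superadditivity and exchangeability, the skeleton of $\bP^{(n)}$ has entropy at most $Cn\sigma$ relative to that of $R^{\otimes n}$. By \eqref{eq:euler} and Pinsker's inequality, the skeletons of $\bP^{(n)}$ and $P_c^{\otimes n}$ are within $C\sqrt{n\sigma}$ in total variation.

Under either law, each path satisfies
\[
\E\max_k\sup_{t_k\le t\le t_{k+1}}|X^i_t-X^i_{t_k}|\le C\tau^{1/4}\le C\sqrt\sigma .
\]
Indeed, the drift contributes at most $C\sqrt\tau$, by \eqref{eq:energy} or the boundedness of $\nabla u$. The Brownian part is estimated by summing its fourth moments over $k$. Replacing the paths in a test function by the linear interpolations of their skeletons, we obtain $\mathbf d(\bP^{(n)},P_c^{\otimes n})\le Cn\sqrt\sigma$.
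\end{proof}

\section{Proofs of Theorems \ref{thm:limit} and \ref{thm:ground}}
\label{sec:proof-limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
(i) By Lemma \ref{lem:mfg} and \eqref{eq:follmer}, $P_c$ is continuous in $c$. So Theorem \ref{thm:rate} and Lemma \ref{lem:cN} give $\bP^{(n)}\to P_c^{\otimes n}$ and $\cJ^N\to\cJ_c$.

We next find the limit of the congestion cost
\[
\Pi_N:=\frac1N\E^{\bP}\int_0^T\sum_IV(X^I_t)\,dt
\]
by the Hellmann--Feynman argument. For $s>0$, let $\cJ^N(s)$ be the value $\cJ^N$ for the kernel $s\xi$. By \eqref{eq:clambda}, the limiting constant for this kernel is $s\,\fc(s\lambda)$. Hence $\cJ^N(s)\to\cJ_{s\fc(s\lambda)}$. Using $\bP$ as a competitor in Lemma \ref{lem:var} (ii), we have
\[
\cJ^N(s)-\cJ^N(1)\le(s-1)\,\Pi_N .
\]
Divide by $s-1$, let $N\to\infty$, and then let $s\to1$ from each side. Lemma \ref{lem:var} (i) yields
\[
\Pi_N\longrightarrow\frac d{ds}\cJ_{s\fc(s\lambda)}\Big|_{s=1}=\frac cp\,\cM_c-\mathcal D .
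\]
This includes the case $\lambda=\infty$, in which the limit is zero.

Now take $\bQ=\bP$ in \eqref{eq:gap}. The left-hand side tends to zero, and $\E\int_0^Tc\,m_c^{p-1}(t,X^1_t)\,dt\to c\,\cM_c$. By exchangeability, the left-hand side of \eqref{eq:control} tends to
\[
c\,\cM_c-\frac{p-1}p\,c\,\cM_c-\Big(\frac cp\,\cM_c-\mathcal D\Big)=\mathcal D .
\]
Each term $V(X^I)$ is paid by $p$ players, so $J^1(\alpha)=\cJ^N+(p-1)\Pi_N$. Together with \eqref{eq:Jc}, this gives \eqref{eq:value}. The statement on the sign of $\mathcal D$ follows from $\fc'<0$.

(ii) Every subsequence of $(\lambda_N)$ has a further subsequence that converges in $[0,\infty]$, and $\fc(\lambda)<\kappa$ for $\lambda>0$. By (i), it suffices to show that $m_c\ne m_\kappa$ when $c\ne\kappa$. Suppose that $m_c=m_\kappa=:m$. Then \eqref{eq:fp} gives $\nabla\cdot(m\nabla(u_c-u_\kappa))=0$, and so $\nabla u_c=\nabla u_\kappa$ because $m>0$. By \eqref{eq:hjb}, $(c-\kappa)m^{p-1}$ does not depend on $x$. Hence $m_0$ is constant, contrary to the assumption.
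\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
Fix $T>0$, and take $f_0=g=0$ and $m_0=1$. Then $m_c=1$, $u_c=c\,(T-t)$ and $\cJ_c=cT/p$. Since $\psi(0)=e^{-TH_N}1$, Jensen's inequality gives
\[
N\cJ^N\ge-\log\langle1,e^{-TH_N}1\rangle\ge TE_N .
\]
By Theorem \ref{thm:rate} and Lemma \ref{lem:cN}, $\limsup E_N/N\le\fc(\lambda)/p$.

For the converse, let $\Psi>0$ be the normalized ground state. Let $\bQ$ be the law of the diffusion with drift $\nabla\log\Psi$ and initial density $\Psi^2$, which is stationary on the torus. For the present data, $\bR=\bW$ and $\Lambda=c_NT$. The chain rule and Girsanov's theorem give
\[
N\cF(\bQ)=\int\Psi^2\log\Psi^2\,d\mathbf x+TE_N-\frac{Nc_NT}p .
\]
The logarithmic Sobolev inequality on the circle tensorizes. So there is an absolute constant $C_2$ such that
\[
\int\Psi^2\log\Psi^2\,d\mathbf x\le\frac{C_2}2\int|\nabla\Psi|^2d\mathbf x\le C_2E_N .
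\]
Proposition \ref{prop:lower} now yields $(T+C_2)\liminf E_N/N\ge T\fc(\lambda)/p$. Letting $T\to\infty$ completes the proof.
\end{proof}

\section{Concluding remarks}
\label{sec:cr}

\begin{enumerate}
\item \emph{Summary.} For a quadratic control cost and couplings that are integer powers of the density, the open-loop equilibrium is asymptotically described by a local MFG at every interaction range. The coupling constant is the expected one exactly when $\lambda_N\to0$. At the critical range the players spend a positive amount of control energy on avoiding each other, and they pay less than the MFG value.

\item \emph{Closed-loop equilibria.} We prove nothing about closed-loop equilibria, whose Nash system is not linearized by the Cole--Hopf transformation. For $p=2$, a formal computation replaces the two-player equation $-\Delta w+|\nabla w|^2=V$ by $-\Delta w+\frac32|\nabla w|^2=V$. This suggests the constant $\fc(3\lambda/2)$, so that the two information structures would have different limits at the critical range. This is only a conjecture.

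\item \emph{Rates.} We have not tried to optimize the exponent in \eqref{eq:delta}, and we do not expect it to be sharp.

\item \emph{Other Hamiltonians and hard cores.} The entropy formulation is specific to quadratic control costs, and for other growth rates the critical range should change. Hard-core interactions would require a different proof of Proposition \ref{prop:upper}, where the integrability of $V$ controls the discarded interactions.
\end{enumerate}

\end{document}
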